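\documentclass[11pt]{amsart}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\Op}{{\rm Op}_h}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{rem}[Theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Geometric control with an interface]{Geometric control for wave equations with an interface}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the damped wave equation with coefficients that jump across a smooth interface. We prove that the energy decays exponentially under a control condition on the reflected, refracted and gliding rays. The interface may have any shape, the coefficients may be anisotropic, and nothing is assumed about the jumps. When one side absorbs the waves that enter it, we obtain a necessary and sufficient condition, under two non-degeneracy assumptions. In general no condition on the rays can be necessary and sufficient: we construct two media with the same rays and the same damping, only one of which is exponentially stable.
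\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to find out to what extent the rays of geometric optics govern the stabilization of waves in a medium with an interface. Let $\Omega\subset\mathbb{R}^d$, $d\ge 2$, be open, bounded and connected, with smooth boundary $\Gamma_0$. Let $\Gamma\subset\Omega$ be a smooth compact hypersurface without boundary, possibly disconnected, and let $\Omega_j$ be the components of $\Omega\setminus\Gamma$. We consider the problem
\begin{equation}\label{eq:1.1}
\left\{
\begin{array}{l}
(n(x)\partial_t^2-\nabla c(x)\nabla+m(x)\partial_t)u=0\quad\mbox{in}\quad\Omega\setminus\Gamma,\\
u\mbox{ and }\langle c\nabla u,\nu\rangle\mbox{ are continuous across }\Gamma,\\
u=0\quad\mbox{on}\quad\Gamma_0,
\end{array}
\right.
\end{equation}
where $\nu$ is a unit normal. The restrictions $c_j,n_j,m_j$ of the coefficients to $\Omega_j$ are as follows: $c_j\in C^\infty(\overline\Omega_j)$ is a real symmetric positive definite matrix, $n_j\in C^\infty(\overline\Omega_j)$ is positive, and $m_j\in C(\overline\Omega_j)$ is non-negative. We suppose that $m\not\equiv 0$. The question is whether the energy
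$$E(t)=\int_\Omega n|\partial_tu|^2+\langle c\nabla u,\nabla u\rangle$$
satisfies, with a constant $C>0$ independent of the solution,
\begin{equation}\label{eq:1.2}
E(t)\le Ce^{-t/C}E(0),\quad t\ge 0.
\end{equation}

Without an interface the answer is given by the geometric control condition of Rauch and Taylor \cite{kn:RT} and of Bardos, Lebeau and Rauch \cite{kn:BLR}; see also \cite{kn:BG}. The corresponding control problem with an interface was raised by Lions (Chapter 6 of \cite{kn:L}), who treated by multipliers a star-shaped inclusion in which the waves are faster than outside. This method has recently been extended to rough coefficients in \cite{kn:EIMO}, and it requires the jumps to have a sign. Strictly convex interfaces with ordered speeds are studied in \cite{kn:CPV}, \cite{kn:CV}. For the opposite order of the speeds, total reflection produces long-lived waves \cite{kn:PV}.

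The propagation of singularities for transmission problems was studied by Hansen \cite{kn:Han}, and that of semiclassical measures, under geometric hypotheses, by Miller \cite{kn:M}. The work closest to ours is that of Gagnon \cite{kn:G}; see also \cite{kn:BCDG}. He gives sufficient conditions for boundary observability for a strictly convex inclusion in a strictly convex planar domain, with constant speeds, the larger one inside. He also points out that interference may prevent one from drawing conclusions from a single observed ray. To our knowledge, a geometric control theorem for a general interface has not been available, and it was not known whether (\ref{eq:1.2}) can be characterized in terms of rays. We settle both questions.

We first describe the rays. Set $g_j(x,\xi)=n_j^{-1}\langle c_j\xi,\xi\rangle$ and $\Sigma_j=\{g_j=1,\ x\in\overline\Omega_j\}$. By geodesics we mean integral curves of $\frac12H_{g_j}$ in $\Sigma_j$. Near $\partial\Omega_j$ we use the normal geodesic coordinates $(y,x')$ of $g_j$, with $y>0$ in $\Omega_j$, so that
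$$g_j=\eta^2+r_j(y,x',\xi').$$
Put $r_j^0=r_j|_{y=0}$ and $k_j=\partial_yr_j|_{y=0}$. The hyperbolic, glancing and elliptic regions in $T^*\partial\Omega_j$ are
$$\cH_j=\{r_j^0<1\},\quad \cG_j=\{r_j^0=1\},\quad \cE_j=\{r_j^0>1\}.$$
The strictly gliding and the diffractive sets are $\cG_j^g=\cG_j\cap\{k_j>0\}$ and $\cG_j^d=\cG_j\cap\{k_j<0\}$. Near a point of $\Gamma$ we label the two sides by $+$ and $-$, in either order, and we set $\cG_*=\cG_+\cap\cG_-$. Let $X$ be the compact space obtained from the disjoint union of the $\Sigma_j$ by identifying the points over $\Gamma\cup\Gamma_0$ which have the same $(x',\xi')$.

A {\it ray} is a continuous curve $\gamma$ in $X$ with the following two properties.
\begin{itemize}
\item[(R1)] While $\gamma$ is over some $\Omega_j$, it is a geodesic.
\item[(R2)] Near $\Gamma\cup\Gamma_0$ the coordinates $(y,x',\xi')$ of $\gamma(t)$ are locally Lipschitz in $t$. For almost every $t$ such that $y=0$, the derivative of $(x',\xi')$ is a convex combination of the vectors $\frac12H_{r_j^0}$, taken over the sides $j$ for which $\gamma(t)\in(\cG_j\setminus\cG_j^d)\cup\cG_*$. In particular, there is such a side.
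\end{itemize}
Thus a ray may be reflected or refracted at $\Gamma$, or glide along it, and many rays may pass through one point. A ray is {\it undamped} if $m=0$ along its geodesic arcs and (R2) holds using only sides on which $m_j=0$ at $\gamma(t)$. A {\it billiard ray} in $\Omega_j$ is a ray which stays over $\overline\Omega_j$ and for which (R2) holds with the side $j$ alone and with $\gamma(t)\in\cG_j\setminus\cG_j^d$. These are the usual generalized rays of $\Omega_j$ (see Lemma \ref{5.1}).

A point $\rho\in\cH_j$ is the end point of one incoming and one outgoing geodesic in $\Omega_j$. Short initial arcs of these geodesics will be called the {\it branches} of $\rho$. The impedance is $Z_j(\rho)=|\langle c_j\xi,\nu\rangle|$, where $(x,\xi)\in\Sigma_j$ lies over $\rho$. We call $K\subset X$ a {\it trapped set} if it has the following three properties.
\begin{itemize}
\item[(T1)] $K$ is the closure of a non-empty union of undamped rays defined on $\mathbb{R}$.
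\item[(T2)] If $\rho\in K\cap\cH_+\cap\cH_-$, then either $K$ contains at least three of the four branches of $\rho$, or $Z_+(\rho)=Z_-(\rho)$ and $K$ contains the incoming branch on one side and the outgoing branch on the other.
\item[(T3)] If $\rho\in K\cap\cG_+^g\cap\cH_-$, then $K$ contains at least one of the two branches of $\rho$.
\end{itemize}
We can now state the main theorem.

\begin{Theorem}\label{1.1}
If there is no trapped set, then (\ref{eq:1.2}) holds.
\end{Theorem}

In particular, (\ref{eq:1.2}) holds if no ray defined on $\mathbb{R}$ is undamped, which is the direct analogue of the condition of \cite{kn:BLR}. Properties (T2) and (T3) weaken this requirement considerably. For example, they permit an inclusion without damping, although all its billiard rays are undamped.

For the converse we will use the assumptions
\begin{equation}\label{eq:1.3}
\cG_*=\emptyset,
\end{equation}
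\begin{equation}\label{eq:1.4}
\mbox{no geodesic of $g_j$ has a contact of infinite order with $\partial\Omega_j$.}
\end{equation}
For scalar $c$, (\ref{eq:1.3}) says that the two speeds differ at every point of $\Gamma$. A billiard ray in a component $\Omega_+$, defined on $\mathbb{R}$, will be called {\it totally reflected} if it never meets $(\cH_+\cup\cG_+^g)\cap\cH_-$. We say that $\Gamma$ has an {\it absorbing side} if there is a union $\Omega'$ of components, containing exactly one side of each point of $\Gamma$, for which one of the following holds:
\begin{itemize}
\item[(a)] the boundary values of $m$ from $\Omega'$ are positive on $\Gamma$;
\item[(b)] all glancing points of $\Omega'$ over $\Gamma$ are diffractive, and every geodesic in $\Omega'$ issued from $\Gamma$ reaches $\{m>0\}$ before it meets $\Gamma\cup\Gamma_0$ again.
\end{itemize}

\begin{Theorem}\label{1.2}
Assume (\ref{eq:1.3}) and (\ref{eq:1.4}). If there is an undamped totally reflected ray, then (\ref{eq:1.2}) fails. If in addition $\Gamma$ has an absorbing side, then (\ref{eq:1.2}) holds if and only if there is no such ray.
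\end{Theorem}

Our last result shows that, without an absorbing side, no condition on the rays is equivalent to (\ref{eq:1.2}).

\begin{Theorem}\label{1.3}
For every $d\ge 2$ there are $\Omega$, $\Gamma$ with $\Omega\setminus\Gamma=\Omega_+\cup\Omega_-$, and $0\le m\in C^\infty(\overline\Omega)$, with the following properties. Let $\sigma>0$ and take the scalar coefficients
$$c_+=3,\quad n_+=1,\quad c_-=n_-=\sigma,$$
whose rays do not depend on $\sigma$. Then every billiard ray in $\Omega_+$ or in $\Omega_-$, defined on $\mathbb{R}$, meets $\{m>0\}$. However, (\ref{eq:1.2}) holds if and only if $\sigma\ne 3\pm2\sqrt2$.
\end{Theorem}

\begin{rem}\label{1.4}
Theorem \ref{1.3} also shows that the condition of \cite{kn:BLR}, imposed on each side of $\Gamma$ separately, does not imply (\ref{eq:1.2}). The example is an interferometer of Mach--Zehnder type, closed by two mirrors.
\end{rem}

\begin{rem}\label{1.5}
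In case (a) no convexity of $\Gamma$ is required. Case (b) covers a strictly convex inclusion in a homogeneous medium with $m>0$ near $\Gamma_0$. The coefficients inside the inclusion are then restricted only by (\ref{eq:1.3}) and (\ref{eq:1.4}), and the speeds may be in either order.
\end{rem}

\begin{rem}\label{1.6}
By a theorem of Haraux \cite{kn:Har}, (\ref{eq:1.2}) holds if and only if there are $T,C>0$ such that the solutions of (\ref{eq:1.1}) without the term $m\partial_t$ satisfy
\begin{equation}\label{eq:1.5}
E(0)\le C\int_0^T\int_\Omega m|\partial_tu|^2.
\end{equation}
Hence the three theorems are also statements about internal observability in large time. We do not determine the minimal time, and we do not treat interfaces which meet $\Gamma_0$.
\end{rem}

Here is an outline of the proofs. In Section 2 we show that the Cauchy data of a high-frequency solution are microlocally $o(h^{-1/2})$ everywhere, and bounded at the points of $X$ outside $\cG_*$. In Section 3 we extend the solution by zero from each side and use the jump formula to relate its semiclassical measure to these data. Both devices are classical; versions close to ours are Lemmas 2.5, 2.7 and 4.3 of \cite{kn:V}. Where the data are bounded we obtain boundary identities of the type found in \cite{kn:GL}, \cite{kn:BG}, \cite{kn:M}, \cite{kn:GLS}.

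At $\cG_*$ only the weaker bound is available. It is enough to give a continuity equation on $X$, with test symbols of the kind used in \cite{kn:MS}, \cite{kn:Va}. Ambrosio's superposition principle then decomposes the measure into rays, with no assumption on the order of contact. In Section 4 we check that the support of the measure is a trapped set. Property (T2) extends the rule of \cite{kn:G} that two observed outgoing branches determine the incoming ones. Theorems \ref{1.2} and \ref{1.3} are proved in Sections 5 and 6.

\section{Estimates for the Cauchy data on the interface}

Let $G$ be the positive selfadjoint operator on $L^2_n=L^2(\Omega;n\,dx)$ defined by the form $\int\langle c\nabla u,\nabla u\rangle$ on $H_0^1(\Omega)$. By elliptic regularity for transmission problems (Chapter 4 of \cite{kn:Mc}) we have $\|u\|_{H^2(\Omega_j)}\lesssim\|Gu\|_{L^2_n}$. Write $\cD_t=-ih\partial_t$ and $\cD_y=-ih\partial_y$. We call a sequence $u=u_h(t,x)$, $h\to0$, {\it admissible} if $u(t)\in D(G)$, $\|u(t)\|_{L^2_n}=1$ and, in $L^2_{loc}(\mathbb{R};L^2_n)$,
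\begin{equation}\label{eq:2.1}
h^2Gu=O(1),\quad (h^2G-\cD_t^2)u=o(h),\quad(\cD_t+1)u=o(1).
\end{equation}
In this section and the next one we fix such a sequence. For the semiclassical calculus and measures we refer to \cite{kn:Z}.

We work near a point of $\Gamma\cup\Gamma_0$, in normal coordinates with the same $x'$ on both sides. Put $z=(t,x')$ and $\zeta=(\tau,\xi')$. On the side $j$ write $n\,dx=\kappa_j\,dy\,dx'$ and $v_j=\kappa_j^{1/2}u$. We drop the index $j$ when only one side is involved. By (\ref{eq:2.1}),
$$Pv=o(h),\quad P=\cD_y^2+\cR,$$
where $\cR$ is a formally symmetric semiclassical differential operator in $z$, depending on $y$, with principal symbol $R=r-\tau^2$. We set $p=\eta^2+R$. The norms and scalar products on $\{y>0\}$ and $\{y=0\}$ are taken with respect to Lebesgue measure, and those on $\{y=0\}$ carry the index $0$. All pseudodifferential operators are chosen with kernels compactly supported in the chart.

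The functions $\cD_y^kv$, $k\le2$, are locally bounded in $L^2$. The inequality
\begin{equation}\label{eq:2.2}
h\|V\|_0^2\le2\|V\|\,\|\cD_yV\|
\end{equation}
shows that $f_j=v_j|_{y=0}$ and $w_j=\cD_yv_j|_{y=0}$ are $O(h^{-1/2})$ in $L^2_{loc}$. By the transmission conditions we may define, on $y=0$,
$$f=u_+=u_-,\quad w=\kappa_+\cD_yu_+=-\kappa_-\cD_yu_-.$$
Then, with smooth functions $b_\pm$,
\begin{equation}\label{eq:2.3}
f_\pm=\kappa_\pm^{1/2}f,\quad w_\pm=\pm\kappa_\pm^{-1/2}w+hb_\pm f.
\end{equation}
On $\Gamma_0$ there is only the side $+$, and $f=0$.

\begin{lemma}\label{2.1}
Let $a(y,z,\zeta)$ be smooth and compactly supported in $\{y\ge0\}$, and let $A=\Op(a)$, $A'=\Op(\partial_ya)$. Then
\begin{equation}\label{eq:2.4}
ih^{-1}\langle[P,A\cD_y^l]v_j,v_j\rangle=-B_l(a)+o(1),\quad l=0,1,
\end{equation}
where
$$B_0(a)=\langle Aw_j,f_j\rangle_0+\langle Af_j,w_j\rangle_0-ih\langle A'f_j,f_j\rangle_0,$$
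$$B_1(a)=\langle Aw_j,w_j\rangle_0-\langle A\cR f_j,f_j\rangle_0-ih\langle A'w_j,f_j\rangle_0.$$
In particular, $B_l(a)=O(1)$.
\end{lemma}

{\it Proof.} Suppose first that $v$ is smooth, and apply the Green formula
$$\langle PV,v\rangle-\langle V,Pv\rangle=ih\left(\langle\cD_yV,v\rangle_0+\langle V,\cD_yv\rangle_0\right)$$
to $V=A\cD_y^lv$. For $l=1$ use also
$$\langle A\cD_yPv,v\rangle=\langle Pv,\cD_yA^*v\rangle+ih\langle APv,v\rangle_0$$
and $\cD_y^2-P=-\cR$. We get
$$\langle[P,A\cD_y^l]v,v\rangle=\langle A\cD_y^lv,Pv\rangle-\langle Pv,\cD_y^lA^*v\rangle+ihB_l(a).$$
The operator $h^{-1}[P,A\cD_y^l]$ is a polynomial of degree at most two in $\cD_y$, whose coefficients are uniformly bounded tangential operators. Hence the identity extends by density to our $v$, and the left-hand side of (\ref{eq:2.4}) is bounded. It remains to use $Pv=o(h)$.
\eproof

Let $\cU$ be the open set of points $(z,\zeta)$ for which $\Op(\chi)f$ and $\Op(\chi)w$ are bounded in $L^2$, for some $\chi\in C_0^\infty$ equal to $1$ near the point.

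\begin{prop}\label{2.2}
Over $\Gamma_0$ every point belongs to $\cU$. Over $\Gamma$ the set $\cU$ contains the points where $R_+<0$, or $R_-<0$, or exactly one of $R_\pm$ vanishes. Moreover, for every $\chi(z,\zeta)\in C_0^\infty$,
\begin{equation}\label{eq:2.5}
\|\Op(\chi)f\|_0+\|\Op(\chi)w\|_0=o(h^{-1/2}).
\end{equation}
\end{prop}

{\it Proof.} We may take all symbols real. For $s(z,\zeta)\in C_0^\infty$ put
$$F(s)={\rm Re}\,\langle\Op(s)f,f\rangle_0,\quad W(s)={\rm Re}\,\langle\Op(s)w,w\rangle_0.$$
Since $f,w=O(h^{-1/2})$, an operator of norm $O(h)$ contributes $O(1)$ to such expressions. Hence $\|\Op(\chi)f\|_0^2=F(\chi^2)+O(1)$, and the sharp G{\aa}rding inequality gives $F(s)\ge-C$ for $s\ge0$. The same is true for $w$ and $W$. Lemma \ref{2.1} with $l=1$ and $a|_{y=0}=\kappa_\pm s$, together with (\ref{eq:2.3}), gives
\begin{equation}\label{eq:2.6}
W(s)-F(\kappa_\pm^2R_\pm s)=O(1).
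\end{equation}
This settles the case of $\Gamma_0$. If $R_+<0$ or $R_-<0$ on ${\rm supp}\,\chi$, it yields $W(\chi^2)+\delta F(\chi^2)\le C$ for some $\delta>0$. If exactly one of $R_\pm$ vanishes at a point, then $\kappa_+^2R_+-\kappa_-^2R_-\ne0$ near it. Subtracting the two relations (\ref{eq:2.6}) we find that $F(s)$, and hence $W(s)$, is bounded for all $s$ supported there. This proves the assertions about $\cU$.

To prove (\ref{eq:2.5}), fix $\varepsilon>0$ and write $\chi=\chi_1+\chi_2$, where $\chi_1$ is supported in $\{R_+<0\}\cup\{R_-<0\}$, $|\chi_2|\le|\chi|$, and $R_\pm\ge-\varepsilon$ on ${\rm supp}\,\chi_2$. We already know that $\Op(\chi_1)f=O(1)$. Choose $0\le\phi(y)\le1$, with $\phi=1$ near $0$, such that $R_\pm\ge-2\varepsilon$ on the support of $\phi\chi_2$. The functions $V_\pm=\phi\Op(\chi_2)v_\pm$ satisfy $PV_\pm=o(1)$ and $\limsup\|V_\pm\|\le C$, with $C$ independent of $\varepsilon$. We have
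$$\langle PV_\pm,V_\pm\rangle=\|\cD_yV_\pm\|^2+\langle\cR_\pm V_\pm,V_\pm\rangle+ih\langle\Op(\chi_2)w_\pm,\Op(\chi_2)f_\pm\rangle_0.$$
By (\ref{eq:2.3}) the last scalar product is $\pm\langle\Op(\chi_2)w,\Op(\chi_2)f\rangle_0+O(1)$. Thus the boundary terms add up to $O(h)$. Summing over the two sides and using the sharp G{\aa}rding inequality, we obtain $\limsup\|\cD_yV_\pm\|^2\le C\varepsilon$. By (\ref{eq:2.2}),
$$\limsup h\|\Op(\chi)f\|_0^2\le C\varepsilon^{1/2}.$$
Since $\varepsilon$ is arbitrary, (\ref{eq:2.5}) holds for $f$. For $w$ it now follows from (\ref{eq:2.6}).
\eproof

\section{Study of the semiclassical measures}

After extraction of a subsequence, let $\mu_j$ be the semiclassical measure of ${\bf 1}_{\Omega_j}n^{1/2}u$ on $T^*(\mathbb{R}\times\mathbb{R}^d)$. In normal coordinates it is the measure of $\theta v_j$, where $\theta$ is the characteristic function of $\{y>0\}$. On $\cU$ we may also define measures by
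$$\langle\Op(s)f,f\rangle_0\to\beta_{ff}(s),\quad\langle\Op(s)f,w\rangle_0\to\beta_{fw}(s),\quad\langle\Op(s)w,w\rangle_0\to\beta_{ww}(s).$$
They form a non-negative Hermitian matrix $\beta$. In particular, $\beta_{fw}$ vanishes on every Borel set on which $\beta_{ww}$ does.

\begin{prop}\label{3.1}
The measure $\mu_j$ is supported in $\{\tau=-1,\ g_j=1\}$, which we identify with $\mathbb{R}\times\Sigma_j$, and the projection of $\sum\mu_j$ to $\mathbb{R}$ is $dt$. Let $F_\pm=a_0^\pm+a_1^\pm\eta$, with real $a_l^\pm$ as in Lemma \ref{2.1}. If $a_0^+=a_0^-$ and $a_1^\pm=0$ on $y=0$, then
\begin{equation}\label{eq:3.1}
\sum_\pm\mu_\pm(H_pF_\pm)=0.
\end{equation}
If instead the restrictions of $a_l^\pm$ to $y=0$ are supported in $\cU$, then
\begin{equation}\label{eq:3.2}
\mu_\pm(H_pF_\pm)=\mp2\,{\rm Re}\,\beta_{fw}(a_0^\pm)-\beta_{ww}(a_1^\pm/\kappa_\pm)+\beta_{ff}(\kappa_\pm R_\pm a_1^\pm).
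\end{equation}
Near $\Gamma_0$ both formulas hold with the side $+$ alone.
\end{prop}

{\it Proof.} We use the jump formulas
$$\theta\cD_yv=\cD_y(\theta v)+ihf_j\otimes\delta(y),\quad\theta\cD_y^2v=\cD_y(\theta\cD_yv)+ihw_j\otimes\delta(y).$$
Let $\varphi(y,z,\eta,\zeta)\in C_0^\infty$. For a suitable $\chi\in C_0^\infty$,
$$\|\Op(\varphi)(hf_j\otimes\delta)\|_{L^2}\lesssim h^{1/2}\|\Op(\chi)f_j\|_0+O(h^\infty).$$
This tends to zero by (\ref{eq:2.5}), and the same holds for $w_j$. Hence
$$\langle\Op(\varphi)\theta\cD_y^kv,\theta v\rangle\to\mu_j(\varphi\eta^k),\quad k\le2.$$
Since $\theta Pv\to0$ and $(\cD_t+1)\theta v\to0$, we get the assertion on the support.

Multiplication by $\theta$ is bounded on the semiclassical space $H^{1/4}$, uniformly in $h$. So $\theta v$ is locally bounded in this space, and no mass is lost at infinite frequency. This identifies the projection of $\sum\mu_j$. It also allows us to take $\varphi=a(y,z,\zeta)\psi(\eta/L)$ above, with $\psi=1$ near $0$, and to let $L\to\infty$, the error being $O(L^{-1/4})$ uniformly in $h$. Thus $\langle\Op(a)\cD_y^kv,v\rangle\to\mu_j(a\eta^k)$ for $k\le2$, and Lemma \ref{2.1} gives
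$$\mu_\pm(H_pF_\pm)=-\lim\left(B_0(a_0^\pm)+B_1(a_1^\pm)\right).$$
By (\ref{eq:2.3}) and (\ref{eq:2.5}), with the symbols restricted to $y=0$,
$$B_0(a)=\pm2\,{\rm Re}\,\langle\Op(a)f,w\rangle_0+o(1),$$
$$B_1(a)=\langle\Op(a/\kappa_\pm)w,w\rangle_0-\langle\Op(\kappa_\pm R_\pm a)f,f\rangle_0+o(1).$$
Both (\ref{eq:3.1}) and (\ref{eq:3.2}) follow.
\eproof

\begin{lemma}\label{3.2}
The measure $\mu_j$ gives no mass to $\{y=0,\ \eta\ne0\}$. On $\cU\cap\{R_j=0\}$ we have
\begin{equation}\label{eq:3.3}
\beta_{ww}=\kappa_jk_j\,{\bf 1}_{\{y=0\}}\mu_j.
\end{equation}
In particular, $\mu_j$ gives no mass to the points over $\cG_j^d\setminus\cG_*$.
\end{lemma}

{\it Proof.} Let $\phi\in C_0^\infty(\mathbb{R})$ be equal to $1$ near $0$. Apply (\ref{eq:3.1}) with $F=y\eta\,\phi(y/\varepsilon)s(z,\zeta)$ on the side $j$ and with $F=0$ on the other side. As $\varepsilon\to0$, dominated convergence gives $\mu_j(2\eta^2s{\bf 1}_{\{y=0\}})=0$, which is the first assertion.

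Next, apply (\ref{eq:3.2}) with $a_0=0$ and $a_1=s\,\phi(y/\varepsilon)\phi(R/\varepsilon)$, where $s\in C_0^\infty(\cU)$. Then
$$H_p(a_1\eta)=-a_1\partial_yR+\eta H_pa_1.$$
We have $H_py=2\eta$ and $H_pR=2\eta\partial_yR$, while $\eta^2=-R=O(\varepsilon)$ on ${\rm supp}\,a_1\cap{\rm supp}\,\mu_j$. Hence $\eta H_pa_1$ is uniformly bounded on ${\rm supp}\,\mu_j$ and tends to zero pointwise there. In the limit we get (\ref{eq:3.3}). The last assertion follows from $\beta_{ww}\ge0$ and Proposition \ref{2.2}.
\eproof

Where $R_\pm<0$ we put $Z_\pm=\kappa_\pm\sqrt{-R_\pm}$. For $\tau=-1$ these are the impedances of the introduction, up to a factor common to both sides. Define the non-negative measures
\begin{equation}\label{eq:3.4}
\begin{aligned}
\beta_\pm^{\rm in}&=(4Z_\pm)^{-1}\left(Z_\pm^2\beta_{ff}\mp2Z_\pm{\rm Re}\,\beta_{fw}+\beta_{ww}\right),\\
\beta_\pm^{\rm out}&=(4Z_\pm)^{-1}\left(Z_\pm^2\beta_{ff}\pm2Z_\pm{\rm Re}\,\beta_{fw}+\beta_{ww}\right).
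\end{aligned}
\end{equation}
Up to the factor $(4Z_\pm)^{-1}$, they are the measures of $Z_\pm f\mp w$ and of $Z_\pm f\pm w$, respectively.

Let $s(z,\zeta)\in C_0^\infty$ be real and supported near a point where $R_j<0$, and let $y_1>0$ be small. Define $s^{\rm in}$ on $\{p=0,\ 0\le y\le y_1\}$ as follows. It vanishes for $\eta\ge0$, while for $\eta<0$ it is constant along $H_p$ and equals $s$ on $y=0$. Define $s^{\rm out}$ in the same way, with the signs of $\eta$ reversed.

\begin{lemma}\label{3.3}
Let $\phi(y)$ be smooth and non-increasing, with $\phi(0)=1$ and $\phi=0$ for $y\ge y_1$. Then
\begin{equation}\label{eq:3.5}
\beta_j^{\rm in}(s)=\mu_j\left(|\eta\phi'|s^{\rm in}\right),\quad\beta_j^{\rm out}(s)=\mu_j\left(|\eta\phi'|s^{\rm out}\right).
\end{equation}
\end{lemma}

{\it Proof.} On $\{p=0\}$ we have $\eta=\pm\sqrt{-R}$. Hence $\phi s^{\rm in}$ coincides there with a function $a_0+a_1\eta$, where $a_0=s/2$ and $a_1=-s/(2\sqrt{-R})$ on $y=0$. Since $H_p$ is tangent to $\{p=0\}$ and $H_p(\phi s^{\rm in})=2\eta\phi's^{\rm in}$, the first identity is (\ref{eq:3.2}). The second one is obtained in the same way.
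\eproof

Taking $\phi'<0$ on $[0,y_1)$ and using Lemma \ref{3.2}, we see that if $\beta_j^{\rm in}$ and $\beta_j^{\rm out}$ vanish near a hyperbolic point, then $\mu_j$ vanishes near the two points above it.

Write the image of $\sum\mu_j$ in $\mathbb{R}\times X$ as $dt\otimes\overline\mu_t$, with probability measures $\overline\mu_t$. The main result of this section is the following

\begin{Theorem}\label{3.4}
The family $\overline\mu_t$ can be chosen weakly continuous. There is a probability measure $\Pi$ on $C(\mathbb{R};X)$, carried by rays, such that $\gamma(t)$ has the law $\overline\mu_t$ for every $t$. If $m_j=0$ on ${\rm supp}\,\mu_j$ for all $j$, then $\Pi$ is carried by undamped rays.
\end{Theorem}

{\it Proof.} We use the superposition principle (Lemma 8.1.2 and Theorem 8.2.1 of \cite{kn:AGS}), which reads as follows. Let probability measures $\lambda_t$ on $\mathbb{R}^N$ solve $\partial_t\lambda_t+{\rm div}(b\lambda_t)=0$ on a bounded interval, with a bounded Borel field $b(t,\cdot)$. Then $\lambda_t$ has a weakly continuous version on the closed interval. This version is the law at time $t$ under a probability measure carried by the absolutely continuous solutions of $\dot\gamma=b(t,\gamma)$.

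Define a map $\iota$ from the disjoint union of the $\Sigma_j$ to $\mathbb{R}^N$ by listing the functions
$$\chi(y,x')\,(1,\ \pm y,\ x',\ \xi',\ y\eta),\qquad\chi(x)\,(1,\ x,\ \xi).$$
In the first group $\chi$ runs over finitely many cutoffs in charts near $\Gamma\cup\Gamma_0$, given by the same expression on both sides, and $\pm$ is the side. In the second group $\chi$ runs over finitely many cutoffs supported in $\Omega\setminus\Gamma$. We require that the sets $\{\chi\ne0\}$ cover $\overline\Omega$. Then $\iota$ induces a homeomorphism of $X$ onto its image, which is a smooth embedding over each $\Omega_j$. We identify $X$ with this image.

Let $\Phi$ be a polynomial on $\mathbb{R}^N$ and let $\psi\in C_0^\infty(\mathbb{R})$. Since $\eta^2=1-r_j$ on $\Sigma_j$, near the boundary $\psi(t)\Phi\circ\iota$ has the form $a_0+a_1\eta$, where on $y=0$ we have $a_1=0$ and $a_0$ is the same on both sides. Over $\Omega_j$ the measure $\mu_j$ is invariant under $H_p$, by (\ref{eq:2.1}). A partition of unity and (\ref{eq:3.1}) therefore give
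$$\sum_j\mu_j\left(\left(\partial_t+\tfrac12H_{g_j}\right)(\psi\,\Phi\circ\iota)\right)=0.$$
By density this holds for all $\Phi\in C^1$. So $\overline\mu_t$ solves the continuity equation, with $b(t,\rho)$ the conditional mean of $\frac12H_{g_j}\iota$ over the finitely many points lying above $\rho$. Apply the superposition principle on each interval $[k,k+1]$, $k\in\mathbb{Z}$. The laws at the integer times agree, so the resulting measures can be concatenated by conditioning on the end points. This defines $\Pi$, and its curves lie in the closed set $X$.

Over $\Omega_j$ we may take $b=\frac12H_{g_j}\iota$, which gives (R1). By Lemma \ref{3.2}, at $dt\otimes\overline\mu_t$-almost every point over $\Gamma\cup\Gamma_0$ the conditional mean involves only points of ${\rm supp}\,\mu_j$ which lie over $(\cG_j\setminus\cG_j^d)\cup\cG_*$. At these points the $(x',\xi')$ component of $H_{g_j}$ is $H_{r_j^0}$. By Fubini's theorem, $\Pi$-almost every curve spends zero time in the exceptional set. This gives (R2). The last assertion follows as well, because almost every curve lies in ${\rm supp}(dt\otimes\overline\mu_t)$.
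\eproof

\section{Exponential decay in the absence of trapped sets}

We begin with a standard reduction.

\begin{lemma}\label{4.1}
The estimate (\ref{eq:1.2}) fails if and only if there are $h\to0$ and $u_h\in D(G)$ such that, in $L^2_n$,
\begin{equation}\label{eq:4.1}
\|u_h\|=1,\quad(h^2G-1)u_h=o(h),\quad m^{1/2}u_h=o(1).
\end{equation}
\end{lemma}

{\it Proof.} The generator $\mathcal{A}(U,V)=(V,-GU-n^{-1}mV)$ on the energy space is dissipative and has compact resolvent. It has no imaginary eigenvalue. Indeed, the eigenfunction would vanish on the non-empty open set $\{m>0\}\setminus\Gamma$, and hence in some $\Omega_j$ by unique continuation. Its Cauchy data on $\partial\Omega_j$ would vanish, so it would vanish in the adjacent components, and finally in $\Omega$. By the Gearhart--Pr\"uss theorem \cite{kn:P} and complex conjugation, (\ref{eq:1.2}) therefore fails if and only if $(\mathcal{A}+ih^{-1})(U,V)\to0$ for some unit vectors $(U,V)$ and some $h\to0^+$.

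Given (\ref{eq:4.1}), we normalize $(ihu_h,u_h)$. Conversely, given $(U,V)$, the real part of the scalar product with $(U,V)$ shows that $m^{1/2}V\to0$. It follows that $V+i\sqrt GU\to0$ and that $a=V-i\sqrt GU$ satisfies $(\sqrt G-h^{-1})a\to0$. In particular, $a-2V\to0$. We obtain $u_h$ by normalizing ${\bf 1}_{[-1,1]}(\sqrt G-h^{-1})a$.
\eproof

We can now prove Theorem \ref{1.1}. Suppose that (\ref{eq:1.2}) fails and let $u_h$ satisfy (\ref{eq:4.1}). The sequence $e^{-it/h}u_h$ is admissible, its measures are invariant under translations in $t$, and $m_j=0$ on ${\rm supp}\,\mu_j$. We will show that $K={\rm supp}\,\overline\mu_t$ is a trapped set.

By Theorem \ref{3.4}, $\Pi$-almost every curve is an undamped ray which lies in $K$ at all rational times, and hence at all times. The positions of these rays at $t=0$ are dense in $K$. This proves (T1).

By (T1) and the continuity of the geodesic flow, a geodesic arc in $\Omega_j$ is either contained in $K$ or disjoint from it. Suppose that a branch of $\rho$ is not in $K$. In (\ref{eq:3.5}) take $\phi'$ supported in $(0,y_1)$ and $s$ supported close to $(t,-1,\rho)$. We find that the corresponding measure $\beta_j^{\rm in}$ or $\beta_j^{\rm out}$ vanishes near this point.

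Let $\rho\in K\cap\cH_+\cap\cH_-$. The measures $\beta_+^{\rm in}$, $\beta_+^{\rm out}$, $\beta_-^{\rm in}$, $\beta_-^{\rm out}$ correspond to the linear forms
$$Z_+f-w,\quad Z_+f+w,\quad Z_-f+w,\quad Z_-f-w.$$
Suppose that two branches are not in $K$ and that their forms are independent at $\rho$. Since $\beta\ge0$, we get $\beta=0$ near $(t,-1,\rho)$. Then both measures $\mu_\pm$ vanish near $\rho$, which contradicts $\rho\in K$. So any two missing branches have dependent forms. This is possible only if $Z_+(\rho)=Z_-(\rho)$ and the missing branches are exactly the first and the fourth, or exactly the second and the third. This proves (T2).

Finally, let $\rho\in\cG_+^g\cap\cH_-$ and suppose that neither branch is in $K$. As before, $\beta=0$ and $\mu_-=0$ near $\rho$. By (\ref{eq:3.2}), $\mu_+(H_pF)=0$ for all $F=a_0+a_1\eta$ with coefficients supported near $\rho$. Using $\eta^2=-R$ and polynomial approximation in $\eta$, we extend this to all smooth $F$ supported near $\rho$. Thus, near $\rho$, the measure $\mu_+$ is invariant under the flow of a smooth extension of $H_p$ across $y=0$. Along this flow $\dot y=\eta$ and $\ddot y=-\frac12\partial_yr_+\le-\delta<0$. Hence every orbit starting close enough to $\rho$ enters $\{y<0\}$ while still near $\rho$. Since $\mu_+=0$ there, $\mu_+$ vanishes near $\rho$, and $\rho\notin K$. This proves (T3) and Theorem \ref{1.1}.
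\eproof

\section{Study of the totally reflected rays}

In this section we assume (\ref{eq:1.3}) and (\ref{eq:1.4}) and prove Theorem \ref{1.2}. We need two lemmas.

\begin{lemma}\label{5.1}
A billiard ray in $\Omega_j$ is determined by any one of its points.
\end{lemma}

{\it Proof.} Under (\ref{eq:1.4}) this is known for the generalized bicharacteristics of Melrose and Sj\"ostrand (see \cite{kn:MS} and Section 24.3 of \cite{kn:Ho}). These are the curves which have isolated reflections at hyperbolic points, follow the geodesic flow in the interior and at diffractive points, and are differentiable at the other glancing points, with $\dot y=\dot\eta=0$ and tangential velocity $\frac12H_{r^0}$. We check that a billiard ray has these properties.

Near a hyperbolic or diffractive boundary time, almost every time is an interior one. On each interior interval $y$ is strictly monotone or strictly convex, respectively, so it cannot vanish at both ends. Hence the boundary time is isolated, and the ray is reflected or continues as a geodesic.

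Let now $\gamma(0)\in\cG_j\setminus\cG_j^d$. The tangential velocity is $\frac12H_r$ almost everywhere, and hence everywhere by continuity. The function $k(t)=\partial_yr(\gamma(t))$ is Lipschitz, with $k(0)\ge0$. The function $e=1-r=\eta^2$ satisfies $\dot e=-k\dot y$ and $|\dot y|\le e^{1/2}$ almost everywhere. So, with the maxima taken between $0$ and $t$,
$$e(t)=-k(t)y(t)+\int_0^t\dot k\,y\le C|t|\max y\le Ct^2\max e^{1/2}.$$
Hence $\eta=O(t^2)$ and $y=O(|t|^3)$, as required.
\eproof

\begin{lemma}\label{5.2}
For every $\rho\in X$ there is an admissible sequence solving $(\partial_t^2+G)u=0$ for which $\overline\mu_0=\delta_\rho$.
\end{lemma}

{\it Proof.} Let first $\rho$ lie over $\Omega_j$. Take a normalized coherent state $u_0\in C_0^\infty(\Omega_j)$ concentrating at $\rho$. Then $(h^2G-1)u_0\to0$, so $u=e^{-it\sqrt G}u_0$ is admissible. For $a\in C_0^\infty(T^*\Omega_j)$ and $A=\Op(a)$ put, with scalar products in $L^2_n$,
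$$Q(t)=\langle A\cD_tu,u\rangle+\langle Au,\cD_tu\rangle=-2\langle Au,u\rangle+o(1).$$
We have $\cD_tQ=\langle[A,h^2G]u,u\rangle=O(h)$. Hence $\overline\mu_t(a)=a(\rho)+O(|t|)$, and $\overline\mu_0=\delta_\rho$. By Theorem \ref{3.4}, $\overline\mu_t$ is supported within distance $C|t|$ of $\rho$ in $X\subset\mathbb{R}^N$, with $C$ independent of $\rho$.

A boundary point $\rho$ is a limit of interior points $\rho_k$. After extraction the corresponding measures converge weakly, and a diagonal choice gives an admissible sequence whose measure is their limit. For this sequence $\overline\mu_t$ is supported within distance $C|t|$ of $\rho$.
\eproof

Let $\gamma$ be an undamped totally reflected ray in $\Omega_+$. By (\ref{eq:1.4}) it is not a geodesic contained in $\partial\Omega_+$. So we may assume that $\gamma(0)$ is an interior point or belongs to $\cG_+^g$. In the latter case it lies over $\Gamma_0$ or in $\cE_-$. Take the sequence of Lemma \ref{5.2} with $\rho=\gamma(0)$.

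\begin{prop}\label{5.3}
We have $\overline\mu_t=\delta_{\gamma(t)}$ for all $t\ge0$.
\end{prop}

{\it Proof.} Suppose that this holds for $0\le t\le t_0$. By continuity it is enough to prove it for slightly larger $t$. Put $\rho=\gamma(t_0)$ and $\widetilde\rho=(t_0,-1,\rho)$. Note that $\Pi$-almost every ray coincides with $\gamma$ on $[0,t_0]$. There are three cases, and in the last two we have $t_0>0$ and $\widetilde\rho\in\cU$.

Suppose that $\rho$ is not over $\Gamma$, or that $\rho\in\cE_-$. Then all rays issued from $\rho$ are billiard rays in $\Omega_+$ for a short time, the same for all of them. Lemma \ref{5.1} gives the claim.

Suppose that $\rho\in\cH_+\cap\cG_-$. In (\ref{eq:3.5}) take $y_1$ small, $\phi'<0$ on $[0,y_1)$, and let $s$ decrease to the characteristic function of $\{\widetilde\rho\}$. Since $\dot y=\eta$ along $\gamma$, the first identity gives $\beta_+^{\rm in}(\{\widetilde\rho\})=1$. The measure $\mu_-$ gives no mass to $\{t=t_0\}$, so (\ref{eq:3.3}) yields $\beta_{ww}(\{\widetilde\rho\})=0$, and hence $\beta_{fw}(\{\widetilde\rho\})=0$. By (\ref{eq:3.4}), $\beta_+^{\rm out}(\{\widetilde\rho\})=1$. The second identity in (\ref{eq:3.5}) now reads
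$$\int_{t_0}^{t_1}\left|\frac{d}{dt}\phi(y(\gamma(t)))\right|\overline\mu_t(\{\gamma(t)\})\,dt=1,$$
where $t_1$ is the first time after $t_0$ at which $y=y_1$. The weight is positive and has integral one. Hence $\overline\mu_t=\delta_{\gamma(t)}$ on $[t_0,t_1]$.

Suppose finally that $\rho\in\cG_+\cap\cH_-$. During a short time after $t_0$, a ray issued from $\rho$ cannot glide on the side $-$. It can enter $\Omega_-$ only along an outgoing transversal geodesic, which does not return to $\Gamma$ in that time. Until it does so, it coincides with $\gamma$, by Lemma \ref{5.1}. Thus, near $\widetilde\rho$, the measure $\mu_+$ is carried by the graph of $\gamma$, and $\mu_-$ by $\{\eta>0\}$. In particular, $\beta_-^{\rm in}=0$ near $\widetilde\rho$.

By (\ref{eq:3.2}) with $a_1=0$, near $\widetilde\rho$ the measure ${\rm Re}\,\beta_{fw}$ is supported in the part of the graph of $\gamma$ lying over $\Gamma$. These points are in $\cH_-$. Since $\gamma$ is totally reflected, they are in $\cG_+$ and satisfy $k_+\le0$. By (\ref{eq:3.3}), $\beta_{ww}$ vanishes on them, and so does $\beta_{fw}$. Therefore ${\rm Re}\,\beta_{fw}=0$ and $\beta_-^{\rm out}=\beta_-^{\rm in}=0$ near $\widetilde\rho$. It follows that $\mu_-=0$ near $\widetilde\rho$, which proves the claim.
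\eproof

The measures $\mu_j$ of the other components can charge $\gamma$ only at points of $\cG_-$. These points lie in $\cH_+$, so they occur at isolated times and carry no mass. Since $m_+=0$ along $\gamma$, Proposition \ref{5.3} gives, for every $T$,
$$h^2\int_0^T\int_\Omega m|\partial_tu|^2\to0,\quad\mbox{while}\quad h^2E(0)\to2.$$
Thus (\ref{eq:1.5}) fails, and so does (\ref{eq:1.2}). This is the first assertion of Theorem \ref{1.2}.

Suppose now that $\Gamma$ has an absorbing side, which we label by $-$, and that (\ref{eq:1.2}) fails. By Theorem \ref{1.1} there is a trapped set $K$. Let $\gamma\subset K$ be an undamped ray defined on $\mathbb{R}$. Over $\Omega\setminus\Gamma$ we have $m=0$ on $K$, and $K$ contains every geodesic arc that it meets. Under either (a) or (b), it follows that $K$ contains no geodesic arc in $\Omega'$ with an end point on $\Gamma$. Moreover, an undamped ray cannot use the side $-$ of $\Gamma$ in (R2).

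Hence, if $\gamma$ meets $\overline{\Omega'}\setminus\Gamma$, it is a billiard ray which never meets $\Gamma$, so it is totally reflected. Otherwise $\gamma$ is a billiard ray in a single component $\Omega_+$, because the components outside $\Omega'$ have disjoint closures. As $K$ contains no branch on the side $-$, (T2) and (T3) show that $\gamma$ avoids $(\cH_+\cup\cG_+^g)\cap\cH_-$. So $\gamma$ is again totally reflected. This completes the proof of Theorem \ref{1.2}.
\eproof

\section{Two media with the same rays}

In this section we prove Theorem \ref{1.3}. In the plane of the first two coordinates consider the points
$$A=(0,0),\quad B=(2\sqrt3,0),\quad C=(\sqrt3,1),\quad D=(\sqrt3,-3),$$
$$M=(-\sqrt3,1),\quad N=B+(1/\sqrt3,-1).$$
Let $S$ be the union of the segments $MA$, $AC$, $CB$, $AD$, $DB$, $BN$. Let $\Gamma$ be the boundary of a smooth convex body in $\{x_2\le0\}$ which contains $D$ and $N$ in its interior. We require that $\Gamma$ coincides with $\{x_2=0\}$ near $A$ and $B$.

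Let $\Omega$ be a large ball from which four small disjoint smooth convex bodies, the mirrors, have been removed. They do not meet $\Gamma$, and each of them meets $S$ at exactly one of the points $M,C,D,N$ and is flat near that point. The flat faces are parallel to $\{x_2=0\}$ at $C$ and $D$, orthogonal to $MA$ at $M$, and orthogonal to $BN$ at $N$. Let $\Omega_+$ and $\Omega_-$ be the parts of $\Omega$ outside and inside $\Gamma$. Choose a smooth $m\ge0$ which vanishes exactly on $S$.

The speeds are $\sqrt3$ in $\Omega_+$ and $1$ in $\Omega_-$. When the segments are oriented from left to right, their covectors are
$$\xi=\left(\tfrac12,\pm\tfrac1{2\sqrt3}\right)\quad\mbox{in}\quad\Omega_+,\qquad\xi=\left(\tfrac12,\pm\tfrac{\sqrt3}2\right)\quad\mbox{in}\quad\Omega_-.$$
Hence the three segments at $A$ are branches of one point of $\cH_+\cap\cH_-$, and the same is true at $B$. At both points $Z_-/Z_+=\sigma$. The missing branch is the incoming one in $\Omega_-$ at $A$, and the outgoing one in $\Omega_+$ at $B$. A billiard ray in $\Omega_+$ which runs along $S$ leaves it at $B$, and one in $\Omega_-$ leaves it at $A$. So every billiard ray meets $\{m>0\}$. Set
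$$q=\frac{(Z_+-Z_-)^2}{4Z_+Z_-}=\frac{(1-\sigma)^2}{4\sigma}.$$
Since $q=1$ exactly when $\sigma=3\pm2\sqrt2$, the theorem follows from the next two lemmas.

\begin{lemma}\label{6.1}
If $q\ne1$, then (\ref{eq:1.2}) holds.
\end{lemma}

{\it Proof.} Otherwise we have the stationary measure of Section 4. It is carried by rays lying over $S$, and these run along the segments. By invariance, its restriction to each oriented segment is a constant weight times the travel time along the segment. By (\ref{eq:3.5}), these weights are the masses per unit time of $\beta_\pm^{\rm in}$ and $\beta_\pm^{\rm out}$ at the end points. On $\Gamma_0$ we have $f=0$, so $\beta^{\rm in}=\beta^{\rm out}$ and the weight is unchanged by a reflection.

Let $\alpha_1$ and $\alpha_2$ be the weights of $ACB$ and $ADB$, oriented from left to right. At $A$ we have $\beta_-^{\rm in}=0$, that is, the measure of $Z_-f+w$ vanishes. By (\ref{eq:3.4}),
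$$\beta_+^{\rm out}=\frac{(Z_+-Z_-)^2}{4Z_+}\beta_{ff},\quad\beta_-^{\rm out}=Z_-\beta_{ff},$$
so $\alpha_1=q\alpha_2$. At $B$ the measure of $Z_+f+w$ vanishes, and
$$\beta_+^{\rm in}=Z_+\beta_{ff},\quad\beta_-^{\rm in}=\frac{(Z_+-Z_-)^2}{4Z_-}\beta_{ff},$$
so $\alpha_2=q\alpha_1$. Since $q\ge0$ and $q\ne1$, we get $\alpha_1=\alpha_2=0$. Then $\beta_{ff}$, and with it $\beta$, vanishes at both points. Hence the weights of $MA$ and $BN$ vanish too. The opposite orientation is treated in the same way, with incoming and outgoing branches exchanged. Thus the measure is zero, which is a contradiction.
\eproof

\begin{lemma}\label{6.2}
If $q=1$, then (\ref{eq:1.2}) fails.
\end{lemma}

{\it Proof.} We construct a sequence satisfying (\ref{eq:4.1}). The reflection coefficient $s=(1-\sigma)/(1+\sigma)$ satisfies $s^2=1/2$. Hence
\begin{equation}\label{eq:6.1}
1-s=\sigma(1+s),\quad s=\sigma(2+3s).
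\end{equation}
The travel time is $\ell=2/\sqrt3$ along $MA$, $AC$, $CB$, $BN$, and $3\ell$ along $AD$, $DB$. Take
$$h=\ell\,(2\pi k+\pi/4)^{-1},\quad k\in\mathbb{N},\quad\varepsilon=h^{1/4},\quad\omega=e^{i\ell/h}=e^{i\pi/4}.$$

Fix a real non-zero $\chi\in C_0^\infty(\mathbb{R}^{d-1})$ and let $x'$ denote the coordinates on $\{x_2=0\}$. Each segment $e$ has exactly one end point $Q_e\in\{A,B\}$ on $\Gamma$. Let $\chi_e$ be the function which is constant in the direction of $e$ and equals $\chi((x'-Q_e)/\varepsilon)$ on $\{x_2=0\}$. If $P_e$ is the left end point of $e$ and $\xi_e$ is its covector, put
$$b_e(x)=\chi_e(x)\exp\left(ih^{-1}\langle\xi_e,x-P_e\rangle\right)$$
in the thin tube around $e$ bounded by the two flat faces at its ends, and $b_e=0$ elsewhere. For small $h$ this function is smooth in $\overline\Omega_+$ and in $\overline\Omega_-$. Since $\langle\xi_e,\nabla\chi_e\rangle=0$, we have, in $L^2(\Omega_\pm)$,
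$$(-h^2n^{-1}c\Delta-1)b_e=O\left(h^2\varepsilon^{-2}\varepsilon^{(d-1)/2}\right).$$
Consider
$$U=b_{MA}+\omega s\,b_{AC}-\omega^2s\,b_{CB}+\omega(1+s)b_{AD}+(1+s)b_{DB}-\omega^3(1+2s)b_{BN}.$$
Since $\omega^4=-1$, the function $U$ vanishes on the mirrors at $C$ and $D$, and it is real on the mirrors at $M$ and $N$.

On $\Gamma$ near $A$ all the traces are multiples of $\chi((x'-A)/\varepsilon)e^{ix_1/2h}$. The coefficient is $\omega(1+s)$ on both sides, so $U$ is continuous. The terms of order $h^{-1}$ in $c\,\partial_{x_2}U$ are proportional to $\omega(s-1)$ on the side $+$ and to $-\sigma\omega(1+s)$ on the side $-$. They agree by (\ref{eq:6.1}). Near $B$ the corresponding coefficients of the traces are $-\omega^3s$ and $\omega^3(1+s)-\omega^3(1+2s)$, which are equal. Those of the leading terms in $c\,\partial_{x_2}U$ are $\omega^3s$ and $\sigma\omega^3(2+3s)$, which again agree by (\ref{eq:6.1}).

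Thus the jump $\psi=c_+\partial_{x_2}U_+-c_-\partial_{x_2}U_-$ comes only from the derivatives of the $\chi_e$. It satisfies
$$\|(h\partial_{x'})^\alpha\psi\|_{L^2(\Gamma)}\lesssim\varepsilon^{-1}\varepsilon^{(d-1)/2}.$$
Let $\phi\in C_0^\infty(\mathbb{R})$ be equal to $1$ near $0$. Put $U_1=\frac13x_2\phi(x_2/h)\psi(x')$ for $x_2>0$ and $U_1=0$ elsewhere. Then
$$\|(h\partial_x)^\alpha U_1\|_{L^2(\Omega_+)}\lesssim h^{3/2}\varepsilon^{-1}\varepsilon^{(d-1)/2},\quad|\alpha|\le2.$$
The function $u={\rm Im}\,(U-U_1)$ satisfies the transmission and boundary conditions exactly, so $u\in D(G)$. Moreover,
$$\|u\|_{L^2}\gtrsim\varepsilon^{(d-1)/2},\quad\|(h^2G-1)u\|_{L^2}\lesssim h^{5/4}\varepsilon^{(d-1)/2}.$$
Finally, $u$ is supported within distance $O(\varepsilon)$ of $S$, where $m=o(1)$. After normalization we get (\ref{eq:4.1}), and Lemma \ref{4.1} shows that (\ref{eq:1.2}) fails.
\eproof

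\end{document}
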